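# Source algebras of blocks with one automorphism orbit of simple modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b$ be a $p$-block of a finite group $G$ whose irreducible Brauer characters are conjugate under automorphisms of $G$, and let $\tilde b$ cover $b$ in an overgroup $\tilde G$ with $\tilde G/G$ $p$-solvable. With no assumption on defect groups, we show that $\tilde b$ is Morita equivalent to a twisted group algebra of a $p$-constrained group, through a bimodule whose source is a torsion endopermutation module. That group is $p$-solvable unless $p=5$ and $|\mathrm{IBr}(b)|$ is even, and this exception does occur. It follows that a block with one simple module is basically Morita equivalent to a block of a solvable group, and that Puig's finiteness conjecture holds for all these blocks. In particular, the simple module of a nilpotent block has a torsion source.

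## 1. Introduction

By Puig's theorem [P1], a nilpotent block with defect group $P$ has a source algebra $\mathrm{End}_{\mathcal O}(V)\otimes\mathcal OP$ with $V$ an endopermutation module. This leaves two questions. Which modules $V$ occur? And is there a similar description of all blocks with one simple module?

Throughout, $\mathcal O$ is a complete discrete valuation ring of characteristic zero with algebraically closed residue field $k$ of characteristic $p$. For a block $b$ of a finite group $G$, put $l(b)=|\mathrm{IBr}(b)|$. We call $b$ a *single-orbit block* if $\mathrm{Aut}(G)_b$ is transitive on $\mathrm{IBr}(b)$. A Morita equivalence between blocks is *basic* if its bimodule has an endopermutation source. Such an equivalence preserves defect groups and fusion systems [P3]. An indecomposable endopermutation module with full vertex is *torsion* if its class in the Dade group has finite order. We regard a twisted group algebra $\mathcal O_\alpha L$ as a factor of the group algebra of a finite central $p'$-extension of $L$.

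Jiang, Zhang and Zhou [JZZ, Theorem 1.1] proved that a block with abelian defect groups is inertial if it covers a single-orbit block of a normal subgroup of $p$-power index. Zhang and Zhou [ZZ, Theorem 1.1] then proved that every block with $l(b)=1$ is Morita equivalent to a block of a solvable group, which settles a conjecture of Kessar and Linckelmann. Their theorem makes no assertion about the source of the bimodule. Our main result treats all single-orbit blocks and all defect groups, and it controls the source.

**Theorem 1.1.** *Let $G\trianglelefteq\tilde G$ be finite groups with $\tilde G/G$ $p$-solvable. Let $\tilde b$ be a block of $\tilde G$ with defect group $P$ which covers a single-orbit block $b$ of $G$. Then there are a finite group $L$, with Sylow $p$-subgroup $P$ and $C_L(\mathbf O_p(L))\le\mathbf O_p(L)$, and a class $\alpha\in H^2(L,k^*)$ with the following properties.*

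**1.1.1.** *The algebras $\mathcal O\tilde G\tilde b$ and $\mathcal O_\alpha L$ are Morita equivalent through a bimodule with a torsion endopermutation source. In particular, $\tilde b$ has fusion system $\mathcal F_P(L)$.*

**1.1.2.** *If $p\neq5$ or $l(b)$ is odd, then $L$ is $p$-solvable, and $L$ is solvable when $\tilde G/G$ is.*

**1.1.3.** *If $\tilde G=G$, then every nonabelian composition factor of $L$ is isomorphic to $\mathfrak A_6$.*

*For $p=5$ there is a single-orbit block with $l(b)=2$ which is not basically Morita equivalent to any block of a $5$-solvable group.*

If $P$ is abelian, then $P=\mathbf O_p(L)$ and $\tilde b$ is inertial. So Theorem 1.1 contains both results quoted above.

The proof has three parts. We first remove the components of $G$. To do so we enlarge them, without changing the block up to equivalence, until the Külshammer–Puig theorem applies. We then show that the sources arising in this process are torsion. For groups of Lie type, this is done by comparing the cohomology of a Deligne–Lusztig variety with that of a representation sphere. Finally, we determine the composition factors of the remaining group by the following result.

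**Proposition 1.2.** *Let $G\trianglelefteq\Gamma$ be finite groups, let $Z\le G$ be a central $p'$-subgroup of $\Gamma$, and let $\lambda\in\mathrm{Irr}(Z)$. Assume that $\Gamma$ is transitive on $\mathrm{IBr}(G\mid\lambda)$ and that $G$ is not solvable. Then $p=5$, all nonabelian composition factors of $G$ are isomorphic to $\mathfrak A_6$, and $|\mathrm{IBr}(G\mid\lambda)|$ is even.*

For ordinary characters, solvability is due to Howlett and Isaacs [HI] and to Navarro and Rizo [NR]. The case of a single Brauer character with $p\ne5$ is due to Navarro, Späth and Tiep [NST].

Our first application describes the blocks with one simple module.

**Theorem 1.3.** *A block has exactly one simple module if and only if it is basically Morita equivalent to an algebra $\mathcal O_\alpha L$, where $L$ is solvable, $\mathbf O_{p'}(L)=1$, and $k_\alpha H$ is a matrix algebra for a Hall $p'$-subgroup $H$ of $L$.*

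Puig's finiteness conjecture [L2, Conjecture 6.4.2] predicts that blocks with a given defect group have only finitely many source algebras. For nilpotent blocks it amounts to the conjecture that the module $V$ above is torsion. This is known for $p$-solvable groups [Fe] and for Klein four defect groups [CEKL], and Salminen [Sa] obtained reductions for blocks covering a block of defect zero.

**Theorem 1.4.** *For each finite $p$-group $P$, the blocks $\tilde b$ of Theorem 1.1 with defect group $P$ have only finitely many source algebras, up to isomorphism of interior $P$-algebras. Moreover, the simple module of any nilpotent block has a torsion endopermutation source.*

These results depend on the classification of finite simple groups. They also use the analysis of single-orbit blocks of quasisimple groups in [MNS] and [JZZ], recorded in Proposition 3.1.

Section 2 contains the reduction to quasisimple groups, and Section 3 verifies the conditions it requires. Proposition 1.2 and Theorem 1.1 are proved in Section 4, and the applications in Section 5.

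## 2. Reduction of Theorem 1.1

A $kH$-module is *algebraic* if its tensor powers have only finitely many indecomposable summands up to isomorphism. We use the following standard facts (see [Be], [Fe]).

- Algebraicity is preserved by sums, summands, duals, tensor products, inflation, restriction, induction and tensor induction. It can therefore be tested on a Sylow $p$-subgroup or on a source.
- Modules with cyclic vertex are algebraic, and so are the simple modules of $p$-solvable groups.
- An indecomposable endopermutation $\mathcal OP$-module $V$ with vertex $P$ is torsion if $k\otimes V$ is algebraic.

Let $\mathcal T$ be the class of lattices over finite groups all of whose indecomposable summands have torsion endopermutation sources. It is closed under duals, tensor products, inflation, restriction and induction.

A *triple* $(\Gamma,G,b)$ consists of finite groups $G\trianglelefteq\Gamma$ and a $\Gamma$-stable block $b$ of $G$. It is *transitive* if $\Gamma$ is transitive on $\mathrm{IBr}(b)$. We write $(\Gamma,G,b)\sim(\Gamma',G',b')$ if there are an isomorphism $\Gamma/G\cong\Gamma'/G'$ and a lattice $M\in\mathcal T$ for the fibre product $\Delta=\Gamma\times_{\Gamma/G}\Gamma'$ whose restriction to $G\times G'$ induces a Morita equivalence between $\mathcal OGb$ and $\mathcal OG'b'$.

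**Lemma 2.1.** *The relation $\sim$ is an equivalence relation. It preserves $l(b)$ and transitivity, and it restricts to corresponding subgroups of $\Gamma/G\cong\Gamma'/G'$. For equivalent triples, each block of $\Gamma$ covering $b$ is Morita equivalent to a block of $\Gamma'$ through a bimodule in $\mathcal T$.*

*Proof.* Symmetry follows by taking duals. Suppose that $M$ and $M'$ give two consecutive equivalences. Then $M\otimes_{\mathcal O}M'$ lies in $\mathcal T$ as a lattice for the threefold fibre product $\Delta_3$, and it is projective over the middle group $G'$. If a summand has vertex $Q$ and source $V$, then $Q\cap G'=1$, because $V$ has rank prime to $p$. The $G'$-coinvariants of $\mathrm{Ind}_Q^{\Delta_3}V$ are therefore $\mathrm{Ind}_Q^{\Delta_3/G'}V$. Hence $M\otimes_{\mathcal OG'}M'\in\mathcal T$.

The action of $\Delta$ makes the bijection of simple modules $\Gamma/G$-equivariant. The statement on subgroups is clear. By [Mar, Theorem 3.4], $\mathrm{Ind}_\Delta^{\Gamma\times\Gamma'}M$ induces a Morita equivalence between $\mathcal O\Gamma b$ and $\mathcal O\Gamma'b'$. ∎

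**Lemma 2.2.** *Let $(\Gamma,G,b)$ be a triple, let $N\le G$ be normal in $\Gamma$, and let $c$ be a block of $N$ covered by $b$.*

**2.2.1.** *We have $(\Gamma,G,b)\sim(\Gamma_c,G_c,bc)$.*

**2.2.2.** *If $N=\mathrm{Ker}(b)$, then $(\Gamma,G,b)\sim(\Gamma/N,G/N,\bar b)$, where $\bar b$ is the image of $b$.*

**2.2.3.** *Let $c$ be $\Gamma$-stable and nilpotent with defect group $D$. Assume that the simple $kNPc$-module is algebraic for every $p$-subgroup $P$ of $\Gamma$. Then $(\Gamma,G,b)\sim(\Gamma',G',b')$, where $\Gamma'$ has a normal subgroup $D\times Z\le G'$ with $Z$ a central $p'$-group, and some isomorphism $\Gamma'/DZ\cong\Gamma/N$ maps $G'/DZ$ onto $G/N$.*

*Proof.* The first two statements are given by the $p$-permutation bimodules $\mathcal OGbc$ and $\mathcal OGb$.

For the third, let $P\le\Gamma$ be a $p$-subgroup maximal with $\mathrm{Br}_P(c)\neq0$, and let $i\in(\mathcal ONc)^P$ be a primitive idempotent with $\mathrm{Br}_P(i)\ne0$. The Külshammer–Puig theorem ([KP, Theorem 1.12]; see [PZ] and [CMT] for the grading) provides a group $\Gamma'$ as in the statement with Sylow $p$-subgroup $P$, a block $e$ of $Z$, and an isomorphism of $\Gamma/N$-graded interior $P$-algebras
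$$i\mathcal O\Gamma i\cong E\otimes\mathcal O\Gamma'e,\qquad E=\mathrm{End}_{\mathcal O}(V).$$
Here $V$ is endopermutation and $k\otimes V$ is a source of the simple $kNPc$-module. So $V$ is torsion.

The bimodule $\mathcal O\Gamma i\otimes_EV$ gives a graded Morita equivalence between $\mathcal O\Gamma c$ and $\mathcal O\Gamma'e$. Its identity component $M_1=\mathcal ONi\otimes_EV$ is a lattice for $\Delta_1=\Gamma\times_{\Gamma/N}\Gamma'$. The subgroup $(N\times1)\Delta P\cong N\rtimes P$ has $p'$-index in $\Delta_1$, and over this subgroup $M_1\otimes V^*\cong\mathcal ONi$. Since $\mathcal O$ is a summand of $V^*\otimes V$, the restriction of $M_1$ is a summand of $\mathcal ON\otimes V$. Hence $M_1\in\mathcal T$. The components of degree in $G/N$ form $\mathrm{Ind}_{\Delta_1}^{\Delta}M_1$, and multiplying this lattice by $b$ gives the equivalence. ∎

The next lemma is a group-theoretic form of the duality between gradings and actions of an abelian group. It takes the place of Puig's theorem on nilpotent extensions [P4].

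**Lemma 2.3.** *Keep the notation of Lemma 2.2. Let $N\trianglelefteq K$ with $K/N$ an abelian $p'$-group, and assume that all blocks of $K$ covering $c$ are nilpotent. Suppose that the action of $\Gamma$ on $N$ extends to an action on $K$ in which $N$ acts by conjugation. Then $(\Gamma,G,b)$ is equivalent to a triple $(\Gamma^+,G^+,b^+)$ with the following properties.*

**2.3.1.** *The groups $G^+$ and $G$ have the same nonabelian composition factors, with multiplicities.*

**2.3.2.** *There are normal subgroups $N\le K^+\le G^+$ of $\Gamma^+$, with $K^+/N$ abelian, such that $b^+$ covers a nilpotent block $c^+$ of $K^+$ which covers $c$.*

*Proof.* Put $\Gamma_1=(K\rtimes\Gamma)/\{(n^{-1},n):n\in N\}$. Then $\Gamma_1=K\Gamma$ and $K\cap\Gamma=N$, so $K/N$ acts regularly on $\Omega=\Gamma_1/\Gamma$. Let $\mu\le\mathcal O^*$ be cyclic of order $|K:N|$. Let $A$ be the group of functions $a:\Omega\to\mu$ such that, for each $x\in K$, the ratio $a(x\omega)/a(\omega)$ is independent of $\omega$. Set
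$$\Gamma^+=A\rtimes\Gamma_1,\qquad G^+=A\rtimes KG,\qquad K^+=\mu\times K,$$
where $\mu\le A$ consists of the constant functions. Since $[A,K]\le\mu$ and $[A,N]=1$, both $K^+$ and $N$ are normal in $\Gamma^+$.

Evaluation at the coset $\Gamma$ is a linear character $\varepsilon$ of the $p'$-group $A$. As $A$ separates the points of $\Omega$, the stabilizer of $\varepsilon$ in $\Gamma^+$ is $A\rtimes\Gamma$. Multiplication by the idempotent $e_\varepsilon$ is an isomorphism $\mathcal O\Gamma\to\mathcal O[A\rtimes\Gamma]e_\varepsilon$. Let $b^+$ be the Fong–Reynolds correspondent of $be_\varepsilon$ in $G^+$. Then
$$(\Gamma,G,b)\sim(A\rtimes\Gamma,A\rtimes G,be_\varepsilon)\sim(\Gamma^+,G^+,b^+).$$
Statement 2.3.1 is clear. Since $b^+$ covers $c$, it covers a block of $\mu\times K$ which covers $c$, and such a block is nilpotent. ∎

We now state two conditions on a quasisimple group $X$.

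A *nilpotent envelope* of a block $f$ of $X$ is a finite group $K\trianglerighteq X$ satisfying the following (compare [ZZ, Proposition 3.1]).

- The group $K/X$ is an abelian $p'$-group, $\mathbf Z(X)\le\mathbf Z(K)$, and all blocks of $K$ covering $f$ are nilpotent.
- The action of $\mathrm{Aut}(X)_f$ extends to $K$, with conjugation by $x\in X$ acting on $K$ as conjugation by $x$.

A simple $kX$-module $S$ affords a projective representation of $\mathrm{Aut}(X)_S$. On any $p$-subgroup this lifts uniquely to a linear representation. We call $S$ *stably algebraic* if it is algebraic as a module for a Sylow $p$-subgroup of $\mathrm{Aut}(X)_S$.

**Lemma 2.4.** *Let $H/\mathbf E(H)$ be solvable and let $T$ be a simple $kH$-module. If the simple constituents of the restrictions of $T$ to the components of $H$ are stably algebraic, then $T$ is algebraic.*

*Proof.* We follow [Be] and [Fe]. Let $S$ be a simple constituent of the restriction of $T$ to $N=\mathbf E(H)$. By Clifford theory,
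$$T\cong\mathrm{Ind}_{H_S}^H(\hat S\otimes S'),\tag{2.4.1}$$
where $\hat S$ and $S'$ are simple modules for a finite central $p'$-extension of $H_S$, $\hat S$ extends $S$, and $N$ acts trivially on $S'$. The module $S'$ is algebraic because $H/N$ is solvable.

Write $S=\bigotimes S_i$ according to the components $X_i$, and let $P$ be a Sylow $p$-subgroup of $H_S$. By uniqueness of lifts, $\hat S|_P$ is the tensor product, over the $P$-orbits of components, of the modules tensor induced from the $kN_P(X_i)$-modules $S_i$. These are algebraic. ∎

One quasisimple block needs separate treatment. Let $p=5$ and $X=6.\mathfrak A_6$, and let $\lambda$ be a faithful character of $\mathbf Z(X)$. By [At], $f=e_\lambda$ is a block with ordinary degrees $6,6,12,12$, and $\mathrm{Aut}(X)_f=M_{10}$. Its two irreducible Brauer characters have degree $6$. They take the opposite values $\pm\sqrt2$ on an element of order $8$, and they are interchanged by $M_{10}\setminus\mathfrak A_6$.

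**Lemma 2.5.** *In this situation let $D\in\mathrm{Syl}_5(X)$, let $X_0=N_X(D)$, and let $A_0$ be the stabilizer of $D$ in $M_{10}$. There is an $A_0$-fixed idempotent $j$, generating $\mathcal OXf$ as an ideal, such that multiplication by $j$ is an isomorphism $\mathcal OX_0f\to j\mathcal OXj$.*

*Proof.* As $|D|=5$, the bimodule $\mathcal OXf$ induces a stable equivalence of Morita type between $\mathcal OXf$ and $\mathcal OX_0f\cong\mathcal OD_{10}$. The Green correspondent of a simple $kXf$-module has dimension at most $4$ and congruent to $6$ modulo $5$, so it is simple. By [L1, Theorem 2.1], the nonprojective part $U$ of the bimodule induces a Morita equivalence.

The group $X\rtimes A_0$ acts on $\mathcal OXf$, and $X\times X_0$ acts through a subgroup of index $2$. So we may take $U$ to be the nonprojective part of $\mathcal OXf$ as a lattice for $X\rtimes A_0$. Then $U=\mathcal OXj$ for an $A_0$-fixed idempotent $j$. The remaining assertions express that $U$ is a Morita bimodule. ∎

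**Proposition 2.6.** *Assume the following for every faithful single-orbit block $f$ of a quasisimple group $X$: its simple modules are stably algebraic, and it has a nilpotent envelope unless $(X,p)=(6.\mathfrak A_6,5)$. Then every transitive triple is equivalent to a triple $(\Gamma,G,b)$ with $\mathbf F^*(G)=\mathbf O_p(G)\times Z$, where $Z$ is a central $p'$-subgroup of $\Gamma$.*

*Proof.* Let $\nu(G)$ be the product of the orders of the nonabelian composition factors of $G$. It does not increase on passing to subgroups or quotients. Put $Z=\mathbf O_{p'}(G\cap\mathbf Z(\Gamma))$, and choose a triple in the given class for which $(\nu(G),|G:Z|,|G|)$ is lexicographically minimal.

By 2.2.1, a block of a $\Gamma$-invariant subgroup of $G$ covered by $b$ is $\Gamma$-stable. By 2.2.2, $b$ is faithful. Statement 2.2.3 applies to $\mathbf O_{p'}(G)$, since simple modules of $p$-solvable groups are algebraic, and it gives $\mathbf O_{p'}(G)=Z$. It remains to show that $G$ has no component.

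Let $X$ be a component, and let $N$ be the product of its $r$ conjugates under $\Gamma$. Let $c$ and $f$ be the blocks of $N$ and $X$ below $b$. The block $f$ is faithful, because its kernel lies in $Z$. Identifying the conjugates with $X$ by elements of $\Gamma$ gives an isomorphism $N\cong X^r/Y$, with $Y$ central, and a compatible homomorphism
$$\rho:\Gamma\longrightarrow\mathrm{Aut}(X)_f\wr\mathfrak S_r .$$
By Clifford's theorem, $\Gamma$ is transitive on $\mathrm{IBr}(c)=\mathrm{IBr}(f)^r$. Applying this to constant tuples shows that $f$ is a single-orbit block.

Suppose that $f$ has a nilpotent envelope $K_1$. Then $\Gamma$ acts through $\rho$ on $K=K_1^r/Y$, and Lemma 2.3 applies. By Lemma 2.4, the simple $kK^+Pc^+$-module is algebraic for every $p$-subgroup $P$ of $\Gamma^+_{c^+}$. So we may apply 2.2.1 and 2.2.3 to $c^+$. We obtain an equivalent triple with $\nu(G')\le\nu(G^+/K^+)<\nu(G)$, a contradiction.

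Hence $(X,p)=(6.\mathfrak A_6,5)$ and $c\in\mathcal O\mathbf Z(N)$. With the notation of Lemma 2.5, put $\Gamma_0=\rho^{-1}(A_0\wr\mathfrak S_r)$ and $G_0=G\cap\Gamma_0$. Then $\Gamma=N\Gamma_0$, and $N\cap\Gamma_0=X_0^r/Y$ is solvable. The image $J$ of $j^{\otimes r}$ generates $\mathcal ONc$ as an ideal and is fixed by $\Gamma_0$. Multiplication by $J$ is an isomorphism $\mathcal OG_0c\to J\mathcal OGJ$, because it is an isomorphism on the identity components of these $G/N$-graded crossed products. The $p$-permutation bimodule $\mathcal OGbJ$ therefore gives an equivalence with a triple $(\Gamma_0,G_0,b_0)$. Since $\nu(G_0)<\nu(G)$, this is again a contradiction. ∎

## 3. Blocks of quasisimple groups

Let $\mathbf G$ be a simple simply connected algebraic group over $\overline{\mathbb F}_\ell$ with a Steinberg endomorphism $F$, and put $G=\mathbf G^F$. We call a quasisimple group *generic* if it is a central quotient of such a group $G$.

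Let $\mathcal B$ be the group of abstract automorphisms of $\mathbf G$ generated by the standard field and graph maps, including the exceptional isogenies. It is the direct product of an infinite cyclic group and the group of algebraic graph automorphisms. We take $F\in\mathcal B$ and put $\mathcal D=C_{\mathcal B}(F)/\langle F\rangle$.

We fix a regular embedding $\mathbf G\le\mathbf H$ to which the action of $\mathcal B$ extends. Namely, we take $\mathbf H=\mathbf G$ if $\mathbf Z(\mathbf G)=1$, and otherwise the central product of $\mathbf G$ with a copy of its standard maximal torus. Put $H=\mathbf H^F$. For quasisimple $G$, the map $H\rtimes\mathcal D\to\mathrm{Aut}(G)$ is onto with kernel $\mathbf Z(H)$, and automorphisms of central quotients lift to $G$ [GLS, §2.5].

The following facts are extracted from [MNS] and [JZZ].

**Proposition 3.1.** *Let $f$ be a faithful single-orbit block of a quasisimple group $X$.*

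**3.1.1.** *If $X$ is generic with $\ell=p$, then $f$ is the Steinberg block.*

**3.1.2.** *If $X$ is not generic and $p\nmid|\mathbf Z(X)|$, then $f$ has cyclic defect groups, of order at most $2$ when $p=2$. If moreover $f$ is not nilpotent, then $l(f)=2$, and either $(X,p)=(6.\mathfrak A_6,5)$, or $p=3$ and $X$ is $2.J_2$, $2.HS$, $2.G_2(4)$ or $2.\mathfrak A_n$ with $n\ge8$.*

**3.1.3.** *If $X$ is generic with $\ell\ne p$, regard $f$ as a block of $G$. Then every block $\tilde f$ of $H$ covering $f$ is nilpotent. If the semisimple $p'$-element $s\in\mathbf H^*$ labelling $\tilde f$ is isolated, then $\tilde f$ has a central defect group.*

*Proof.* Statement 3.1.1 is [MNS, Proposition 3.1]. Statement 3.1.2 comes from [MNS, Proposition 2.6, Theorem 2.8 and Proposition 2.11]. For the sporadic defect groups see also [No] and [La]. The nonnilpotent cases are listed in the proof of [JZZ, Lemma 4.3]. Among them, $2.\mathfrak A_5$ and $2.\mathfrak A_6$ are generic, and $2.\mathfrak A_7$ has no faithful $3$-block of defect one.

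For 3.1.3, suppose first that $F$ is a Frobenius map. The proof of [JZZ, Proposition 3.8] gives two alternatives. Either $\tilde f$ is nilpotent by [JZZ, Lemma 3.5], or the Bonnafé–Rouquier correspondent of $f$ in some Levi subgroup $\mathbf L\le\mathbf G$ covers a block of defect zero of $[\mathbf L,\mathbf L]^F$. In the second case the correspondent of $\tilde f$ also covers a block of defect zero of a normal subgroup with abelian quotient. It is therefore nilpotent, and so is $\tilde f$ by [BDR].

Now let $s$ be isolated. If $p$ is bad, the same proof shows that $f$ has defect zero in $G$. Then $p$ does not divide $|\mathbf Z(G)|=|H:G\mathbf Z(H)|$, and $\tilde f$ has central defect. If $p$ is good, the proof of [JZZ, Lemma 3.5] shows that the Jordan correspondent of any $\chi\in\mathrm{Irr}(\tilde f)\cap\mathcal E(H,s)$ has central defect in $C_{\mathbf H^*}(s)^F$. The index of $\mathbf Z(\mathbf H^*)$ in $\mathbf Z(C_{\mathbf H^*}(s))$ involves only bad primes. So $\chi(1)_p=|H:\mathbf Z(H)|_p$, as required.

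For the Suzuki and Ree groups and odd $p$, nilpotency is shown in the proof of [JZZ, Lemma 4.4]. A nonprincipal $2$-block of a group of type ${}^2G_2$ has defect zero or is labelled by an element whose centralizer is a torus, so it is nilpotent too. By [Bu], [Hi] and [Ma], every isolated block of positive defect of these groups has more than one simple module. ∎

**Proposition 3.2.** *A faithful single-orbit block $f$ of a quasisimple group $X$ has a nilpotent envelope unless $(X,p)=(6.\mathfrak A_6,5)$.*

*Proof.* If $f$ is nilpotent, take $K=X$. Otherwise $f$ dominates a nonnilpotent faithful single-orbit block of $\bar X=X/\mathbf O_p(X)$.

Suppose that $\bar X$ is generic. Then $\ell\ne p$ by 3.1.1. The exceptional part of the Schur multiplier is an $\ell$-group, so $X=G/Z$ is generic as well. As in [ZZ], let $K/X$ be the Hall $p'$-subgroup of the abelian group $(H/Z)/X$. Then $\mathrm{Aut}(X)=(H\rtimes\mathcal D_Z)/\mathbf Z(H)$ acts on $K$ as required. By 3.1.3, each block of $K$ covering $f$ is covered by a nilpotent block of $H/Z$. It is nilpotent because $K$ has $p$-power index in $H/Z$.

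Otherwise $\bar X$ occurs in the list in 3.1.2. Then $p$ does not divide the order of the Schur multiplier of its simple quotient, so $X=\bar X$. In the cases with $p=3$ there is a group $K=X.2$ with $K/\mathbf Z(X)=\mathrm{Aut}(X)$; see [At], or take a double cover of $\mathfrak S_n$. It interchanges the two simple modules of $f$. The block of $K$ covering $f$ thus has one simple module and cyclic defect groups, so it is nilpotent. ∎

We turn to algebraicity. The next lemma is the main step. For the relation between representation spheres and the Dade group which underlies it, see [BY].

**Lemma 3.3.** *Let $\mathbf H$ be any connected reductive group in characteristic $\ell\ne p$ with a Steinberg endomorphism $F$, and let $A$ be a finite $p$-group of algebraic automorphisms commuting with $F$. Let $\mathbf U\mathbf L$ be a Levi decomposition of a parabolic subgroup, with both factors $A$-stable and $\mathbf L$ $F$-stable. Put $H=\mathbf H^F$ and $L=\mathbf L^F$. Let $e$ be the idempotent of an $A$-stable series $\mathcal E_p(L,s)$ with $C_{\mathbf H^*}(s)\le\mathbf L^*$.*

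*Let $T_L$ be a simple $kLe$-module whose Bonnafé–Rouquier correspondent $T$ is $A$-stable. Then $T_L$ is $A$-stable. If its extension $\hat T_L$ to $L\rtimes A$ is algebraic, then so is the extension $\hat T$ of $T$ to $H\rtimes A$.*

*Proof.* The group $\Sigma=(H\times L)\rtimes A$ acts on the smooth variety
$$\mathbf Y=\{g\mathbf U: g^{-1}F(g)\in\mathbf U\cdot F(\mathbf U)\}.$$
Its diagonal subgroup $\Delta\cong L\rtimes A$ fixes the point $\mathbf U$. Let $C=\mathrm G\Gamma_c(\mathbf Y,k)e$ be Rickard's bounded complex of $p$-permutation $k\Sigma$-modules [Ri]. By [BR], its only nonzero cohomology group is the Morita bimodule $M$. In particular $T_L$ is $A$-stable, and $\hat T=M\otimes_{kL}\hat T_L$.

We apply the following results of [BDR] to the disconnected group $\mathbf H\rtimes A$.

- A $p$-subgroup of $\Sigma$ with a fixed point on $\mathbf Y$ is $H$-conjugate into $\Delta$. For a $p$-subgroup $Q\le\Delta$, the variety $\mathbf Y^Q$ is the Deligne–Lusztig variety of $C_{\mathbf H}(Q)$ attached to $C_{\mathbf U}(Q)$, and $\mathrm{Br}_Q(C)\simeq\mathrm G\Gamma_c(\mathbf Y^Q,k)\,\mathrm{Br}_Q(e)$ [BDR, §3.A].
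- The idempotent $\mathrm{Br}_Q(e)$ is a sum of idempotents of series of $C^\circ_{\mathbf L}(Q)^F$ which are regular in $C^\circ_{\mathbf H}(Q)$. This means that the connected centralizers of their labels lie in the dual Levi subgroup [BDR, Proposition 4.11 and Theorem 4.14].

By [BR, Théorème 11.7], the cohomology of $\mathrm{Br}_Q(C)$ therefore vanishes outside degree $d_Q=\dim\mathbf Y^Q$.

We also use a criterion of Bouc ([Bo]; see also the appendix of [BDR]). If all Brauer quotients of a bounded complex of $p$-permutation modules have cohomology only in degree $0$, then the complex is homotopy equivalent to a $p$-permutation module in degree $0$.

Apply this first to $C\otimes C^*$. It shows that $M\otimes M^*$ is a $p$-permutation module whose Brauer quotients vanish at all subgroups not conjugate into $\Delta$. Hence $M\otimes M^*$ is relatively $\Delta$-projective. So is $M$, being a summand of $M\otimes M^*\otimes M$. Consequently,
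$$\hat T\ \text{ is a summand of }\ \mathrm{Ind}_{L\rtimes A}^{H\rtimes A}(M|_\Delta\otimes\hat T_L).\tag{3.3.1}$$

Now let $P\in\mathrm{Syl}_p(\Delta)$, and let $\mathfrak t$ be the tangent space of $\mathbf Y$ at $\mathbf U$. Since $p\neq\ell$ and $\mathbf Y^Q$ is equidimensional, $d_Q=\dim\mathfrak t^Q$ for all $Q\le P$. Lift $\mathfrak t$ to a complex representation of $P$. Let $B$ be the reduced chain complex over $k$ of an equivariant triangulation of its one-point compactification.

The $Q$-fixed points form a sphere of dimension $2d_Q$. So $\mathrm{Br}_Q(B)$ has cohomology $k$, in cohomological degree $-2d_Q$. Bouc's criterion therefore applies to $C\otimes C\otimes B$, and shows that $(M\otimes M)|_P$ is a permutation module. Thus $M|_\Delta$ is algebraic, and the lemma follows from (3.3.1). ∎

We return to the regular embedding $\mathbf G\le\mathbf H$, with $\ell\neq p$. Let $\mathcal D_0$ be a $p$-subgroup of $\mathcal D$. Its inverse image in $\mathcal B$ has the form $\mathcal B_0=\langle F_0\rangle\times\langle\gamma\rangle$, where $F_0$ is a Steinberg endomorphism and $\gamma$ is a graph automorphism of order $1$ or $p$. We have $F=F_0^m\delta$, with $m$ a power of $p$ and $\delta\in\langle\gamma\rangle$.

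**Lemma 3.4.** *Let $\mathcal E_p(H,s)$ be $\mathcal D_0$-stable. For a suitable choice of $s$ in its class, one of the following holds.*

**3.4.1.** *Some proper $\gamma$-stable parabolic subgroup of $\mathbf H$ has a $\mathcal B_0$-stable Levi complement $\mathbf L$ such that $C_{\mathbf H^*}(s)\le\mathbf L^*$ and $\mathcal E_p(\mathbf L^F,s)$ is $\mathcal D_0$-stable.*

**3.4.2.** *The element $s$ is isolated. If $\gamma\ne1$, then $s$ is central, or $p=2$ and its centralizer has type $A_2^3$ in $E_6$, or $p=3$ and its centralizer has type $A_1^4$ in $D_4$.*

*Proof.* Let $\mathbf T^*$ be dual to the standard torus $\mathbf T$ of $\mathbf H$, with root system $\Phi$ and Weyl group $W$. Since $\mathbf Z(\mathbf H)$ is connected, the series corresponds to a $\mathcal B_0$-stable $W$-orbit of $p'$-elements $s\in\mathbf T^*$. Moreover, $W_s$ is the Weyl group of $\Phi_s=\{\beta\in\Phi:\beta(s)=1\}$.

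We first move $s$ into $\mathbf S=(\mathbf T^{*\gamma})^\circ$. Some $p$-element $\gamma'\in W\gamma$ fixes $s$; let $n$ be its order. Write $s=s_1^n$ with $s_1\in\langle s\rangle$, and $s_1=\eta_1(\zeta)$ for a cocharacter $\eta_1$. Then $\eta=\sum_{i=0}^{n-1}\gamma'^i\eta_1$ satisfies $\eta(\zeta)=s$ and $\gamma\eta\in W\eta$. After conjugating by $W$, we may assume that $\eta$ is dominant. Then $\gamma\eta$ is dominant too, so $\gamma\eta=\eta$ and $s\in\mathbf S$.

The elements $w\in W$ for which $wF_0$ fixes $s$ form a $\gamma$-stable coset of the reflection subgroup $W_s$. Its unique shortest element $w$ is fixed by $\gamma$, and so has a representative $\dot w\in(\mathbf H^\gamma)^\circ$. By Lang's theorem in that group, the pairs $(F_0,\gamma)$ and $(\dot wF_0,\gamma)$ are conjugate. We may thus assume that $\mathcal B_0$ stabilizes $\mathbf T$ and fixes $s$.

Put $\mathbf S_0=(\mathbf S\cap\bigcap_{\beta\in\Phi_s}\ker\beta)^\circ$ and $\mathbf L^*=C_{\mathbf H^*}(\mathbf S_0)$. This Levi subgroup contains $C_{\mathbf H^*}(s)$, and its root system is $\mathcal B_0$-stable. A generic cocharacter of $\mathbf S_0$ defines a $\gamma$-stable parabolic subgroup with Levi complement $\mathbf L^*$. If $\mathbf L^*\ne\mathbf H^*$, dualizing gives 3.4.1.

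Suppose that $\mathbf L^*=\mathbf H^*$. If $\gamma=1$, then $s$ is isolated. Otherwise let $\bar\Phi_s\subseteq\bar\Phi$ be the sets of restrictions of the roots to $\mathbf S$. Then $\bar\Phi_s$ is a closed subsystem of full rank, and $s$ defines a character of $p'$-order of the finite group $\mathbb Z\bar\Phi/\mathbb Z\bar\Phi_s$. So $s$ is central if this group is a $p$-group.

For $p=2$, the system $\bar\Phi$ has type $B$, $C$, $BC$ or $F_4$. For $p=3$, it has type $G_2$. By the Borel–de Siebenthal list, the quotient fails to be a $p$-group only for $A_2\tilde A_2\subset F_4$ and $A_1\tilde A_1\subset G_2$. In these cases $\Phi_s$ has type $A_2^3$ and $A_1^4$, respectively. ∎

**Proposition 3.5.** *Every simple module $S$ in a single-orbit block $f$ of a quasisimple group $X$ is stably algebraic.*

*Proof.* We use induction on $|X/\mathbf Z(X)|$. We may assume that $S$ is faithful, so that $f$ is faithful and $p\nmid|\mathbf Z(X)|$.

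**Step 1. Nongeneric groups.** Here $|\mathrm{Out}(X)_f|_p$ is $1$ for odd $p$ and at most $2$ for $p=2$. Indeed, $\mathrm{Out}(X)_f$ fixes a faithful character of $\mathbf Z(X)$. Outer automorphisms of order $3$ act without fixed points on the exceptional multipliers, and for the triple covers of $\mathfrak A_6$ and $\mathrm{PSU}_4(3)$ the stabilizer has order $2$ [At].

Let $P\in\mathrm{Syl}_p(\mathrm{Aut}(X)_S)$. Since $p\nmid|\mathbf Z(X)|$, we can identify $P\cap\mathrm{Inn}(X)$ with a Sylow subgroup of $X$ and form a group $XP$. By 3.1.2, the extension of $S$ to $XP$ lies in a block with cyclic defect groups, or in a nilpotent block with Klein four defect groups. In the second case it has trivial source by [CEKL]. In both cases it is algebraic.

**Step 2. Defining characteristic.** By 3.1.1, $S$ is the Steinberg module. A Sylow $p$-subgroup of $\mathrm{Aut}(X)$ has the form $U\rtimes\mathcal D_0$ with $U\in\mathrm{Syl}_p(G)$. It permutes the standard basis of $S$, which is indexed by $U$. So $S$ is stably algebraic.

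From now on, $X$ is generic with $\ell\ne p$. Let $T$ be the simple module of a block $\tilde f$ of $H$ covering $f$, and let $\mathcal D_0$ be a $p$-subgroup of $\mathcal D_T$. In Steps 3 and 4 we show that the extension $\hat T$ of $T$ to $H\rtimes\mathcal D_0$ is algebraic.

**Step 3. Case 3.4.1.** We make $\mathcal D_0$ act algebraically by restriction of scalars, following Digne and Ruhstorfer (see [Ru]). On $\mathbf H^m$ define
$$\tau(g_1,\dots,g_m)=(\delta(g_m),g_1,\dots,g_{m-1}),$$
and let $F_0$ and $\gamma$ act componentwise. The first projection identifies $(\mathbf H^m)^{F_0\tau}$ with $H$, and $\tau$ acts on this group as $F_0^{-1}$. So it identifies $A=\langle\tau,\gamma\rangle$ with $\mathcal D_0$. It also preserves Lusztig series and the condition on the centralizer of $s$. The $m$-th power of the parabolic subgroup in 3.4.1 is $A$-stable, so Lemma 3.3 applies.

The block of $T_L$ has one simple module. By [JZZ, Lemma 2.5], or the argument in Proposition 2.6, the blocks below it of the components of $L=\mathbf L^F$ are single-orbit blocks. These components have smaller simple quotients than $X$, and $L/\mathbf E(L)$ is solvable. By induction and Lemma 2.4, $\hat T_L$ is algebraic. Hence so is $\hat T$.

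**Step 4. Case 3.4.2.** By 3.1.3, $T$ is a projective module for $H/\mathbf O_p(\mathbf Z(H))$. Modulo $\mathbf O_p(\mathbf Z(H))$, the vertex of $\hat T$ is therefore isomorphic to $\mathcal D_0$. This group is cyclic if $\gamma=1$, so assume that $\gamma\neq1$.

Put $\mathbf C=C_{\mathbf H^*}(s)$. Since $\tilde f$ has central defect, some unipotent degree of $\mathbf C^F$ is divisible by $|[\mathbf C,\mathbf C]^F|_p$. The unipotent degrees are $1,t$ in type $A_1(t)$, and $1,t(t\pm1),t^3$ in types $A_2(t)$ and ${}^2A_2(t)$. This excludes the two noncentral possibilities in 3.4.2.

After tensoring with a linear character, we may thus assume that $T$ is the reduction of a unipotent character $\chi$ of defect zero of $H/\mathbf Z(H)$. By [Ge], either $\chi$ is rational, or the type is $E_6$, $p=2$ and $\mathbb Q(\chi)=\mathbb Q(\sqrt{-3})$. In both cases $T^*$ is the Frobenius twist $T^{(p)}$. By uniqueness of extensions, $\hat T^*\cong\hat T^{(p)}$.

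As a module for $(H/\mathbf Z(H))\rtimes\mathcal D_0$, the module $\hat T$ lies in a nilpotent block, so its source $V$ is endopermutation. Its vertex $Q$ maps isomorphically onto the abelian quotient $\mathcal D_0$. Hence the normalizer of $Q$ centralizes $Q$, and $V$ is unique up to isomorphism. It follows that $V^*\cong V^{(p)}$. By Dade's classification for abelian $p$-groups [Da], $V$ is defined over $\mathbb F_p$. So $V\otimes V\cong V\otimes V^*$ is a permutation module, and $\hat T$ is algebraic.

**Step 5. Descent to $G$.** Let $P$ be a Sylow $p$-subgroup of $(H\rtimes\mathcal D)_S$. The simple $k[HP]$-modules over $S$ are the modules $\mathrm{Ind}(\hat S\otimes S')$, as in (2.4.1). We can choose $S'$ of dimension prime to $p$, since the twisted group algebra in question has a module of such dimension, induced from a Sylow $p$-subgroup.

The resulting simple $k[HP]$-module is induced from one of the modules $\hat T$, so it is algebraic. Hence $\hat S\otimes S'$ is algebraic. So is $S'$, because $HP/G$ is solvable. Finally, $\hat S$ is a summand of $\hat S\otimes S'\otimes S'^*$, so $S$ is algebraic as a $kP$-module. ∎

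## 4. Proof of Theorem 1.1

We first prove Proposition 1.2. Let $Z\le G$ be normal subgroups of a finite group $\Gamma$, and let $\lambda\in\mathrm{Irr}(Z)$ be $\Gamma$-invariant. For a prime $q$, let $R/Z\in\mathrm{Syl}_q(\Gamma/Z)$. We call $(\Gamma,G,Z,\lambda)$ *$q$-transitive* if $R$ is transitive on $\mathrm{Irr}(R\cap G\mid\lambda)$.

By passing to an isomorphic character triple, we may always assume that $Z$ is central and $\lambda$ is faithful. If $Z$ is a $p'$-group, the new $Z$ can be chosen to be one as well, and the action on Brauer characters is preserved. The first lemma adapts an argument of [NR].

**Lemma 4.1.** *Let $Z$ be a central $p'$-subgroup, and suppose that $\Gamma$ is transitive on $\mathrm{IBr}(G\mid\lambda)$, a set of size $l$. Then for each prime $q\ne p$ the quadruple is $q$-transitive, and $|\mathrm{Irr}(R\cap G\mid\lambda)|=l_q$.*

*Proof.* Put $Q=R\cap G$, and let $\theta\in\mathrm{Irr}(Q\mid\lambda)$ have the least degree $m$. All degrees in this set are powers of $q$. Let $d$ and $u$ be the common dimensions of the simple and the projective indecomposable $kGe_\lambda$-modules.

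Restriction to $Q$ shows that $m$ divides $d$ and $u$. Both $d$ and $u$ divide $\theta^G(1)=m|G:Q|$. So $d_q=u_q=m$, and the equation $|G:Z|=ldu$ gives $|Q:Z|=l_qm^2$.

Let $\Theta$ be the sum of the $R$-orbit of $\theta$, and let $t$ be the length of this orbit. Then $\Theta^G$ is an $R$-invariant projective character. Every $R$-orbit on $\mathrm{IBr}(G\mid\lambda)$ has length divisible by $l_q$. Hence $l_qm$ divides $tm|G:Q|$, and $t\ge l_q$. Since $\sum_{\psi\in\mathrm{Irr}(Q\mid\lambda)}\psi(1)^2=l_qm^2$, the orbit is the whole set and $t=l_q$. ∎

A related use of Guralnick's theorem for transitive affine groups occurs in [By].

**Lemma 4.2.** *Let $\Gamma$ be a transitive group of affine transformations of a finite affine space $\Omega$ over $\mathbb F_q$, acting irreducibly on the space $V$ of translations. Let $1\ne G\trianglelefteq\Gamma$ with $V\not\le G$. Then $q=2$, and some nonabelian composition factor of $G$ has a proper subgroup of $q$-power index.*

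*Proof.* We have $G\cap V=1$. Let $M\le G$ be minimal normal in $\Gamma$. It is not a $q$-group, since it would then centralize $V$. It has no fixed point on $\Omega$, so it is not a $q'$-group. Thus $M$ is a product of nonabelian simple groups; let $T$ be one of them. As $T$ is subnormal in $\Gamma$, all its orbits have $q$-power length, and some orbit is nontrivial.

Suppose that $q$ is odd. By [Gu], a proper subgroup $B<T$ of index $n=q^a$ is one of the following:

- $\mathfrak A_{n-1}<\mathfrak A_n$;
- a point or hyperplane stabilizer in $\mathrm{PSL}_d(t)$, with $n=(t^d-1)/(t-1)$;
- a subgroup of index $27$ in $\mathrm{PSU}_4(2)$;
- a subgroup of prime index in $\mathrm{PSL}_2(11)$, $M_{11}$ or $M_{23}$.

For given $T$ and $q$, the index $n$ is determined and there are at most $2n$ such subgroups. Their fixed spaces cover $\Omega$. Since $q>2$, one of these spaces has codimension at most $a$. The corresponding subgroup $B$ acts on $V/C_V(B)$, a space of dimension at most $a$, with a $q$-group as kernel. So every $q'$-subgroup of $B$ embeds in $\mathrm{GL}_a(q)$.

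If $a=1$, then $T$ has cyclic Sylow $2$-subgroups, which is impossible. If $T=\mathfrak A_n$ with $n\ge9$, then $B$ contains an elementary abelian $2$-group of rank $(n-3)/2>a$, which is also impossible. The group $\mathrm{PSU}_4(2)$ is excluded because $5\nmid|\mathrm{GL}_3(3)|$. In the linear case, $B$ is transitive on the nontrivial characters of its unipotent radical; note that $t$ is even if $d=2$. This gives $a\ge t^{d-1}-1\ge(q^a-1)/2$, which is false as $q^a\geq5$. ∎

**Lemma 4.3.** *Let $q$ be odd and let $(\Gamma,G,Z,\lambda)$ be $q$-transitive. If $q$ divides the order of a nonabelian composition factor $T$ of $G/Z$, then $q=3$ and $3$ divides the order of the Schur multiplier of $T$.*

*Proof.* We use induction on $|G:Z|$. We may assume that $Z$ is central and $\lambda$ is faithful. Replacing $\lambda$ by its $q$-part and factoring out the kernel, we may also assume that $Z$ is a $q$-group. Let $N/Z\le G/Z$ be minimal normal in $\Gamma/Z$. By Clifford's theorem, $R$ is transitive on $\mathrm{Irr}(R\cap N\mid\lambda)$.

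If $N/Z$ is a $q'$-group, we factor out $\mathbf O_{q'}(N)$ and apply induction.

Suppose that $N/Z$ is a $q$-group, and let $\tau\in\Omega=\mathrm{Irr}(N\mid\lambda)$. Then $(\Gamma_\tau,G_\tau,N,\tau)$ is $q$-transitive. Either $\mathbf Z(N)=Z$ and $|\Omega|=1$, or $N$ is abelian and $\Omega$ is an affine space over the irreducible module $\mathrm{Irr}(N/Z)$. By Lemma 4.2, the group induced by $G$ on $\Omega$ is trivial or contains all translations. So $G_\tau$ has the same nonabelian composition factors as $G$, and induction applies.

Finally, let $N/Z$ be nonabelian of order divisible by $q$. Let $X$ be a component of $N$, and let $x$ be a noncentral $q$-element of $X$. We may assume that $x\in R$. The $R$-fixed part of $\mathbb C[R\cap N]e_\lambda$ is $\mathbb Ce_\lambda$, so $\sum_{g\in R}x^ge_\lambda=0$. Hence
$$x^g=xz\quad\text{for some } g\in\Gamma \text{ and some } q\text{-element } 1\ne z\in Z.\tag{4.3.1}$$
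This $g$ normalizes $X$, so $z\in\mathbf Z(X)$. Thus $q$ divides the order of the Schur multiplier of $X/\mathbf Z(X)$.

If $q\ge5$, then $X$ is a quotient of some $\mathrm{SL}_n(t)$ or $\mathrm{SU}_n(t)$ whose centre has order divisible by $q$. In particular $n\ge5$. Take for $x$ the image of $\mathrm{diag}(\zeta,\zeta^{-1},1,\dots,1)$, where $\zeta$ has order $q$. Automorphisms preserve the multiplicity of the eigenvalue $1$, while multiplication by a nontrivial scalar lowers it. This contradicts (4.3.1). So the conclusion holds for the composition factors of $N/Z$.

The group $\Gamma_1=N_\Gamma(R\cap N)$ contains $R$. Its subgroup $G_1=G\cap\Gamma_1$ is proper in $G$ and satisfies $G=NG_1$. Induction applied to $(\Gamma_1,G_1,Z,\lambda)$ deals with the composition factors of $G/N$. ∎

**Proof of Proposition 1.2.** Let $T$ be a nonabelian composition factor of $G$. By Lemmas 4.1 and 4.3, the prime divisors of $|T|$ lie in $\{2,3,p\}$. Burnside's theorem gives $p\ge5$ and $3\mid|T|$, so $3$ divides the order of the multiplier of $T$. The simple groups with three prime divisors are [He]
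$$\mathfrak A_5,\ \mathfrak A_6,\ \mathrm{PSL}_2(7),\ \mathrm{PSL}_2(8),\ \mathrm{PSL}_2(17),\ \mathrm{PSL}_3(3),\ \mathrm{PSU}_3(3),\ \mathrm{PSU}_4(2).$$
Hence $T\cong\mathfrak A_6$ and $p=5$.

Now suppose that $l=|\mathrm{IBr}(G\mid\lambda)|$ is odd. Choose such a counterexample with $|G:Z|$ minimal and $\lambda$ faithful. Let $N/Z\le G/Z$ be minimal normal in $\Gamma/Z$.

The group $N/Z$ is not a $5$-group, since we could factor out $\mathbf O_5(N)$. Suppose that it is a $q$-group with $q\ne5$, and let $\tau\in\mathrm{Irr}(N\mid\lambda)$. As $\mathfrak A_6$ has no proper subgroup of prime power index, Lemma 4.2 shows as above that $G_\tau$ is not solvable. Moreover, $\mathrm{IBr}(G_\tau\mid\tau)$ is a $\Gamma_\tau$-orbit whose length divides $l$. This contradicts minimality. So $N/Z\cong\mathfrak A_6^n$. By the argument for (4.3.1), applied with $q=2$ and $q=3$, the components of $N$ are isomorphic to $X=6.\mathfrak A_6$.

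Identifying the components by elements of $\Gamma$ gives a homomorphism $\rho:\Gamma\to M_{10}\wr\mathfrak S_n$. The set $\mathrm{IBr}(N\mid\lambda)$ has $2^n$ elements. The number of $G$-orbits on it divides both $2^n$ and $l$, so $G$ is transitive on it.

Put $\Gamma_0=\rho^{-1}(\mathfrak S_n)$ and $G_0=G\cap\Gamma_0$, and let $\theta\in\mathrm{IBr}(N\mid\lambda)$ have $n$ equal tensor factors. Then $\Gamma_\theta=N\Gamma_0$ and $N\cap\Gamma_0=Z$. The module affording $\theta$ extends to $N\rtimes\Gamma_0$, with $\Gamma_0$ permuting the tensor factors. Tensoring with it gives a $\Gamma_0$-equivariant bijection $\mathrm{IBr}(G_0\mid\lambda)\to\mathrm{IBr}(G_\theta\mid\theta)$. Thus $\mathrm{IBr}(G_0\mid\lambda)$ is a $\Gamma_0$-orbit of odd length $l$. By Lemma 4.1, $\mathbb CQ_0e_\lambda$ is a matrix algebra, where $Q_0/Z\in\mathrm{Syl}_2(G_0/Z)$.

Let $\sigma\in M_{10}$ have order $8$. Its square is induced by an element $x\in X$ of order $8$. The values $\pm\sqrt2$ recalled before Lemma 2.5 show that $\sigma(x)=xz$, where $z$ is the central involution. Write $\sigma_i$ and $x_i$ for the copies of $\sigma$ and $x$ in the $i$-th factor.

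Since $|G:G_0|=720^n$, the group $G$ is transitive on the cosets of $\mathfrak S_n$ in $M_{10}\wr\mathfrak S_n$. Hence $B=G\cap\rho^{-1}(\langle\sigma\rangle\wr\mathfrak S_n)$ is transitive on the $8^n$ cosets of $\mathfrak S_n$ in $\langle\sigma\rangle\wr\mathfrak S_n$. Choose $Q/Z\in\mathrm{Syl}_2(B/Z)$ with $Q\ge Q_0$. Then $Q$ is also transitive on these cosets, and $Q\cap G_0=Q_0$. It contains the normal subgroup $B\cap N=Z\langle x_1,\dots,x_n\rangle$ of $B$.

Let $Y$ be the set of $g\in Q$ with $\rho(g)=\sigma_i\pi$ for some $i$ and some $\pi\in\mathfrak S_n$. Then $\mathbb CYe_\lambda$ is a nonzero bimodule over the matrix algebra $\mathbb CQ_0e_\lambda$. It therefore contains a nonzero element commuting with $Q_0$. Let $g$ be in the support of this element. Since $\lambda(z)=-1$, no element of $Q_0$ conjugates $g$ to $gz$.

Write $\rho(g)=\sigma_i\pi$, and let $I$ be the $\pi$-orbit of $i$. Put $m=|I|$ and $x_I=\prod_{j\in I}x_j$. Then $\rho(g^{2m})=\rho(x_I)\pi^{2m}$, so $h=x_I^{-1}g^{2m}$ lies in $Q_0$. But $gx_Ig^{-1}=x_Iz$, and therefore $hgh^{-1}=gz$. This is a contradiction. ∎

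**Proof of Theorem 1.1.** By the Fong–Reynolds correspondence, we may assume that $b$ is $\tilde G$-stable. The amalgamated product of $\tilde G$ and $G\rtimes\mathrm{Aut}(G)_b$ over $G$ is virtually free. So it has a finite quotient $\Gamma$ in which both factors embed. Then $(\Gamma,G,b)$ is a transitive triple with $\tilde G\le\Gamma$.

By Propositions 2.6, 3.2 and 3.5, it is equivalent to a triple $(\Gamma',G',b')$ with $\mathbf F^*(G')=Q\times Z$, where $Q=\mathbf O_p(G')$ and $Z$ is a central $p'$-subgroup of $\Gamma'$. Since $C_{G'}(Q)\le QZ$, we have $b'=e_\lambda$ for some $\lambda\in\mathrm{Irr}(Z)$. Thus Proposition 1.2 applies to $G'$, with $|\mathrm{IBr}(G'\mid\lambda)|=l(b)$. If $\tilde G=G$, we take $L=G'/Z$, and all three assertions follow.

In general, let $H\le\Gamma'$ correspond to $\tilde G$. By Lemma 2.1, $\tilde b$ is Morita equivalent to a block of $H$ through a bimodule in $\mathcal T$. The normal $p$-subgroup $Q$ has a $p$-solvable centralizer in $H$. Under the hypothesis of 1.1.2, $G'$ is solvable, so $H$ is $p$-solvable, and $H$ is solvable if $\tilde G/G$ is.

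Now apply 2.2.1 and 2.2.3 repeatedly, with $\Gamma=G=H$ and $N=\mathbf O_{p'}(H)$. The index $|H:\mathbf O_{p'}(\mathbf Z(H))|$ decreases until $\mathbf O_{p'}(H)$ is central. Each step replaces $H$ by a subgroup containing $Q$, or by a central $p'$-extension of $H/\mathbf O_{p'}(H)$. So the properties of $H$ just listed persist.

At the end, a component of $H$ would centralize $Q$. It would then be $p$-solvable, hence a $p'$-group, hence central. So $H$ has no component, and $\mathbf F^*(H)=\mathbf O_p(H)\times\mathbf O_{p'}(H)$. The block is therefore $\mathcal O_\alpha L$ with $L=H/\mathbf O_{p'}(H)$. This proves 1.1.1 and 1.1.2.

For the last assertion, let $p=5$ and $X=6.\mathfrak A_6$, and let $\lambda$ be a faithful character of $\mathbf Z(X)$. Take a faithful $\mathbb F_5M_{10}$-module $U$ and put $G=U\rtimes X$. Since $C_G(U)=U\times\mathbf Z(X)$, the idempotent $e_\lambda$ is a block of $G$. Its two simple modules are interchanged by $M_{10}$, which acts on both $U$ and $X$. In its fusion system, the automorphism group of $U$ is $\mathfrak A_6$. This cannot happen for a block of a $5$-solvable group. ∎

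## 5. Proofs of Theorems 1.3 and 1.4

**Proof of Theorem 1.3.** Suppose that $l(b)=1$. Theorem 1.1 gives a basic Morita equivalence with $\mathcal O_\alpha L$, where $L$ is solvable and $\mathbf O_{p'}(L)=1$. By Lemma 4.1, $k_\alpha Q$ is a matrix algebra for every Sylow subgroup $Q$ of a Hall $p'$-subgroup $H$. So every simple $k_\alpha H$-module has dimension divisible by $|H|^{1/2}$, and $k_\alpha H$ is a matrix algebra.

Conversely, let $k_\alpha H$ be a matrix algebra. Then each simple $k_\alpha L$-module has dimension at least $|H|^{1/2}$, and its projective cover has dimension at least $|L|_p|H|^{1/2}$. Since $\dim k_\alpha L=|L|_p|H|$, there is only one simple module. ∎

**Proof of Theorem 1.4.** In Theorem 1.1 put $Q=\mathbf O_p(L)\le P$. Then $|L|\le|Q|\,|\mathrm{Aut}(Q)|$. So there are finitely many possibilities for $L$, for $\alpha$ and for the embedding $P\to L$. The Dade group of $P$ is finitely generated [P2], so there are also finitely many possibilities for the torsion source $V$ of the bimodule.

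By [P3, §7] (see also [L2, §9.11]), a source algebra of $\tilde b$ is isomorphic, as an interior $P$-algebra, to
$$e\,(\mathrm{End}_{\mathcal O}(V)\otimes\mathcal O_\alpha L)\,e$$
for some $P$-fixed idempotent $e$. There are finitely many such idempotents up to conjugacy by $P$-fixed units. This proves the first assertion.

If $b$ is nilpotent, then $l(b)=1$ and Theorem 1.1 applies with $\tilde G=G$. The group $L/C_L(Q)$ is a $p$-group, so $L=P$. The simple module of $b$ corresponds to the trivial $kP$-module. It is thus a summand of $\mathrm{Ind}_P^G(k\otimes V)$, and it has vertex $P$. Hence the torsion module $k\otimes V$ is a source of it. ∎
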